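\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Conical limit points and Anosov subgroups]{Conical limit points in flag manifolds and Anosov subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Zariski dense discrete subgroup of a simple Lie group whose limit set in some flag manifold consists of conical points is either Anosov or acts minimally on the Furstenberg boundary. No regularity, antipodality or finite generation is assumed. In particular, a Zariski dense group that is expanding in Sullivan's sense at a nonempty proper closed invariant subset of any flag manifold is Anosov.
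\end{abstract}

\maketitle

\section{Introduction}

Fix an irreducible symmetric space $X=G/K$ of noncompact type, where $G$ is the connected isometry group and $K$ is the stabilizer of a point $o$. Write $\Pi$ for the set of simple restricted roots, $\fa^+$ for the closed Weyl chamber and $\mu:G\to\fa^+$ for the Cartan projection. Each nonempty $\theta\subset\Pi$ determines a flag manifold $\F_\theta$, and $\F=\F_\Pi$ is the Furstenberg boundary. A Zariski dense subgroup $\Gamma<G$ has a unique minimal closed invariant subset $\Lambda_\theta\subset\F_\theta$, called its \emph{limit set} \cite{Be}. We put $\Lambda=\Lambda_\Pi$. This paper is about the following kind of limit point.

\begin{definition}\label{conical}
A point $x\in\F_\theta$ is \emph{conical} if there are $\gamma_n\in\Gamma$, $a_n\in\fa^+$ and $\kappa_n\in K$ such that every $\kappa_n$ maps the base point of $\F_\theta$ to $x$,
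$$\sup_n d(\gamma_no,\kappa_ne^{a_n}o)<\infty,\qquad\text{and}\qquad \alpha(a_n)\to\infty\ \text{ for all }\alpha\in\theta.$$
\end{definition}

In rank one, a discrete group has only conical limit points exactly when it is convex cocompact \cite{BM,Bo}. In higher rank, Kleiner--Leeb \cite{KL} and Quint \cite{Qu} proved that the Zariski dense convex cocompact subgroups of $G$ are the uniform lattices. Kim \cite{Ki} showed that one gets nothing new by asking instead that every limit point in $\partial_\infty X$ be conical along a geodesic ray.

The class that has taken the place of convex cocompact groups is that of the Anosov subgroups of Labourie \cite{La} and Guichard--Wienhard \cite{GW}. By \cite{KLP2,BPS}, it can be defined as follows: $\Gamma$ is \emph{$\theta$-Anosov} if it is finitely generated and there are $c,C>0$ with
$$\alpha(\mu(\gamma))\ge c|\gamma|-C\qquad(\gamma\in\Gamma,\ \alpha\in\theta),$$
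where $|\gamma|$ is the word length.

Kapovich, Leeb and Porti \cite[Theorem 1.1]{KLP1} characterized these groups by their limit sets. For $\theta$ invariant under the opposition involution, a nonelementary discrete group is $\theta$-Anosov if and only if it has three properties:
\begin{itemize}
\item it is \emph{regular}: $\alpha(\mu(\gamma))\to\infty$ as $\gamma\to\infty$, for all $\alpha\in\theta$;
\item it is \emph{antipodal}: distinct points of $\Lambda_\theta$ are opposite;
\item every point of $\Lambda_\theta$ is conical.
\end{itemize}
The first two properties are automatic in rank one. In higher rank they impose rank one behavior from the outset. For Zariski dense groups, regularity can be deduced from an antipodal boundary embedding \cite[Theorem 4.10]{KaL}, but this leaves antipodality as a hypothesis. One would like to know what conicality alone implies. It cannot always imply the Anosov property, since for a uniform lattice every flag is conical. We prove that the only exceptions are groups whose limit set is everything.

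\begin{theorem}\label{main}
Let $\Gamma$ be a Zariski dense discrete subgroup of $G$ and let $\theta\subset\Pi$ be nonempty. If every point of $\Lambda_\theta$ is conical, then $\Gamma$ is $\theta$-Anosov or $\Lambda=\F$.
\end{theorem}

The set $\theta$ need not be invariant under the opposition involution. For instance, a hypothesis on the limit set in projective space suffices, with none on the dual limit set. The case $\Lambda=\F$ cannot occur if $\Gamma$ has a nonempty domain of discontinuity in some flag manifold. We do not prove that $\Gamma$ is a lattice in that case. The equality $\Lambda=\F$ by itself does not force this \cite{DH}.

Sullivan \cite{Su} based his structural stability theorem on two axioms, expansion and hyperbolicity. Anosov subgroups satisfy both \cite{KLP1}, while uniform lattices in higher rank satisfy the first and only a weakened form of the second \cite{KKL}. Following Sullivan, call $\Gamma$ \emph{expanding} at a closed invariant set $Y\subset\F_\theta$ if there is a Riemannian metric on $\F_\theta$ for which each $x\in Y$ admits $\gamma\in\Gamma$ with $\|D_x\gamma(v)\|>\|v\|$ for all $v\ne0$. On proper subsets, expansion alone turns out to characterize Anosov subgroups.

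\begin{corollary}\label{cor}
Suppose that $X$ has rank at least two. For a Zariski dense subgroup $\Gamma<G$, not assumed discrete or finitely generated, the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is $\theta$-Anosov.
\item $\Lambda_\theta\ne\F_\theta$ and every point of $\Lambda_\theta$ is conical.
\item $\Gamma$ is expanding at a nonempty proper closed invariant subset of $\F_\theta$.
\end{enumerate}
\end{corollary}

As an example, let $\Gamma<\mathrm{SL}(d,\mathbb R)$ be Zariski dense and expanding at a nonempty proper closed invariant subset of the Grassmannian of $k$-planes. Then $\Gamma$ is word hyperbolic, and the ratio $\sigma_k(\gamma)/\sigma_{k+1}(\gamma)$ of singular values grows exponentially with $|\gamma|$.

Here is the idea of the proof. Conicality provides paths in the orbit $\Gamma o$ leading to any limit flag, and such a path must cross walls of every type. If some simple root tends to infinity on $\Gamma$, this already gives the Anosov property. Otherwise, a sequence on which that root is bounded gives rise to a closed semigroup in a Levi factor, which preserves a slice of $\Lambda$. For a suitably minimal sequence, wall crossing shows that this semigroup is a group. The group is Zariski dense and not discrete, so the slice contains a whole flag manifold of lower rank. These new limit flags supply new paths, and the argument spreads along the Dynkin diagram.

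Several ingredients have precedents. Paths obtained from expansion are used in \cite{Su,KLP1}, and limits of divergent sequences are studied as maps in \cite{GM}. Kleiner and Leeb \cite{KL} prove rigidity by building a group that preserves a subbuilding. The elements in Step 5 of Lemma \ref{key} are projectivities in the sense of Tits. Step 4 is close in spirit to the criterion of Jacques and Short \cite{JS} for a semigroup of M\"obius transformations to be a group.

\section{Preliminaries}

Until Section \ref{expanding}, $\Gamma$ is a Zariski dense discrete subgroup of $G$.

\subsection{Cartan vectors}

Let $G=KAN$ be the Iwasawa decomposition and $P\supset AN$ the minimal parabolic subgroup, so $\F=G/P$. Points of $\F$ are called \emph{chambers}. The Lie algebra $\fg$ carries the inner product given by the Cartan involution. For $y,y'\in X$ define $H(y,y')\in\fa^+$ by $H(go,ge^ao)=a$. Then $\mu(g)=H(o,go)$, and $H$ is $1$-Lipschitz in each variable.

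\subsection{Parabolic subgroups}

For $I\subset\Pi$ let $Q_I=L_IU_I$ be the standard parabolic subgroup whose Levi factor $L_I$ has simple roots $I$. Thus $\F_\theta=G/Q_{\Pi\setminus\theta}$ and $G=U_IL_IK$. Let $\fu_I$ be the Lie algebra of $U_I$, and let $U_I^-$ be the opposite unipotent subgroup. Let $\mu_I:L_I\to\fa$ be the Cartan projection of $L_I$, whose values are nonnegative on $I$. If $l\in L_{\Pi\setminus\theta}$ and $t\ge0$, then
\begin{equation}\label{dominant}
\|\Ad(l^{-1})|_{\fu_{\Pi\setminus\theta}}\|\le e^{-t}\quad\Longleftrightarrow\quad \alpha(\mu_{\Pi\setminus\theta}(l))\ge t\ \text{ for all }\alpha\in\theta,
\end{equation}
and in this case $\mu_{\Pi\setminus\theta}(l)=\mu(l)$.

Let $\fg_I$ be the semisimple subalgebra generated by the root spaces of $\pm I$. The adjoint action of the Levi factor gives a homomorphism $p_I:Q_I\to\operatorname{Aut}(\fg_I)$, whose image $G_I$ is an open subgroup. We write $X_I$ for the symmetric space of $G_I$. Its Furstenberg boundary is $\R_I=Q_I/P\subset\F$. The simple factors of $\fg_I$, and the factors of $X_I$ and $\R_I$, correspond to the components of $I$ in the Dynkin diagram. Recall that the Dynkin diagram of $\Pi$ is a tree.

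\subsection{The limit set}

By \cite{Be}, $\Lambda_\theta$ is the image of $\Lambda$ and is Zariski dense in $\F_\theta$. Every nonempty relatively open subset of $\Lambda_\theta$ is Zariski dense too, because finitely many of its translates cover $\Lambda_\theta$.

Opposite chambers $c_0,c$ span a maximal flat $F(c_0,c)$. Being opposite is an open condition, so compactness of $\F$ gives the following.

\begin{lemma}\label{opposite}
Suppose that every chamber is opposite to some element of $Z\subset\F$. Then there is $D$ such that every chamber $c_0$ has an opposite $c\in Z$ with $d(o,F(c_0,c))\le D$. \qed
\end{lemma}

Call $\nu\in\Pi$ \emph{saturated} if $gP\in\Lambda$ implies $g\R_{\{\nu\}}\subset\Lambda$. The groups $Q_{\{\nu\}}$ generate $G$, so $\Lambda=\F$ when all simple roots are saturated. The set $\{gP: g\R_I\subset\Lambda\}$ is closed and $\Gamma$-invariant. By minimality,
\begin{equation}\label{sat}
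\text{if $g\R_I\subset\Lambda$ for one $g\in G$, then every root in $I$ is saturated.}
\end{equation}

\subsection{Expansion functions}

Let $I\subset\Pi$ be connected and $\emptyset\ne\theta\subset I$. Let $\fv\subset\fg_I$ be the sum of the root spaces of those positive roots in the span of $I$ that involve a root of $\theta$. Given a chamber $c=\kappa P$ with $\kappa\in K$, write two points of $X$ as $y=\kappa bo$ and $y'=\kappa b'o$ with $b,b'\in AN$. Put
$$f_c^{I,\theta}(y,y')=-\log\|p_I(b'^{-1}b)|_{\fv}\|.$$
This does not depend on the choice of $\kappa$. It is continuous and $G$-invariant as a function of $(c,y,y')$. It satisfies
$$f_c^{I,\theta}(y,y'')\ge f_c^{I,\theta}(y,y')+f_c^{I,\theta}(y',y''),$$
and $|f_c^{I,\theta}(y,y')|$ is at most a constant times $d(y,y')$. In particular it is Lipschitz in $y$ and $y'$. For $I=\Pi$ we have $\fv=\fu_{\Pi\setminus\theta}$, and we write $f^\theta_c$.

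A \emph{$D$-path of type $\theta$ towards $c$} is a sequence $(y_t)_{t\ge0}$ in $X$ with
$$d(y_t,y_{t+1})\le D\qquad\text{and}\qquad f^\theta_c(y_t,y_{t+1})\ge1\qquad(t\ge 0).$$

\section{Proof of the main theorem}

The first two lemmas do not involve $\Gamma$. We will apply them to the spaces $X_I$ as well as to $X$.

\begin{lemma}\label{track}
Put $L=L_{\Pi\setminus\theta}$ and $\fu=\fu_{\Pi\setminus\theta}$. For each $D$ there is $D'$ with the following property. If $(y_t)$ is a $D$-path of type $\theta$ towards $P$ and $d(y_0,Ao)\le D$, then there are $l_t\in L$ with
$$d(y_t,l_to)\le D'\qquad\text{and}\qquad\|\Ad(l_t^{-1}l_0)|_{\fu}\|\le e^{-t}.$$
Consequently there is $C=C(D)$ such that every $D$-path of type $\theta$ satisfies $\alpha(H(y_0,y_t))\ge t-C$ for all $\alpha\in\theta$.
\end{lemma}

\begin{proof}
Let $U=U_{\Pi\setminus\theta}$. Write $y_t=b_to$ with $b_t=l_tv_t$, where $l_t\in L\cap AN$ and $v_t\in U$. Then $v_0$ is bounded in terms of $D$. Also $b_t^{-1}b_{t+1}=u_tm_t$, where $u_t\in U$ and $m_t=l_t^{-1}l_{t+1}$ are bounded in terms of $D$, and
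$$v_{t+1}=m_t^{-1}v_tu_tm_t.$$
Grade $\fu$ by the sum of the coefficients of the roots of $\theta$. This grading is orthogonal, $L$ preserves it, and $U$ acts unipotently with respect to it. Hence $\Ad(m_t^{-1})|_\fu$ is the block diagonal part of $\Ad(b_{t+1}^{-1}b_t)|_\fu$, and its norm is at most $e^{-1}$. This gives the second inequality. If $|\cdot|$ denotes the left invariant Riemannian distance to the identity in $U$, it also gives $|v_{t+1}|\le e^{-1}(|v_t|+|u_t|)$. So $v_t$ is bounded, which is the first inequality.

For the last assertion, use $G$ to move the path to one towards $P$ with $y_0=o$. Then apply \eqref{dominant} to $l_0^{-1}l_t$.
\end{proof}

The next lemma says that a path which passes from one side of a point to the other crosses walls of every type.

\begin{lemma}\label{cross}
Let $\beta_0\in\Pi$. For each $D$ there is $C$ with the following property. Let $(y_t)$ be a $D$-path of type $\{\beta_0\}$ towards $c$. Suppose that $y_0$ lies in a Weyl chamber with apex $y$, that the ideal boundary $c_0$ of this Weyl chamber is opposite to $c$, and that $d(y,F(c_0,c))\le D$. Then for every $\beta\in\Pi$ there is $t$ with $\beta(H(y_t,y))\le C$.
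\end{lemma}

\begin{proof}
All bounds in this proof depend only on $D$. We may assume that $c=P$, $F(c_0,c)=Ao$ and $d(y,o)\le D$. By convexity of the distance function, $y_0$ is within $D$ of $\exp(-\fa^+)o$. Take $l_t$ from Lemma \ref{track} and put $a_t=-\mu_{\Pi\setminus\{\beta_0\}}(l_t)$. For $a\in\fa$, let $a^+$ be the point of $\fa^+$ in its Weyl orbit. Then $|a_{t+1}-a_t|$ and $|H(y_t,y)-a_t^+|$ are bounded.

Let $\omega_\nu\in\fa$, $\nu\in\Pi$, be the basis dual to $\Pi$. The Weyl group of $L_{\Pi\setminus\{\beta_0\}}$ fixes $\omega_{\beta_0}$. So $a_0$ is at bounded distance from a point $a_{-1}$ of a closed Weyl chamber containing $\omega_{\beta_0}$. On the other hand, \eqref{dominant} shows that $a_t\in-\fa^+$ for large $t$, and $-\fa^+$ contains $-\omega_{\beta_0}$.

If $\beta(a^+)>0$, then all closed Weyl chambers $w\fa^+$ containing $a$ have the same vector $v(a)=w\omega_\beta$, and $v(a)$ is locally constant in $a$. Suppose that $\beta(a^+)>0$ along the whole polygon $a_{-1},a_0,a_1,\dots$. Then $v$ is constant on it. So $v$ shares a closed Weyl chamber with $\omega_{\beta_0}$, and another with $-\omega_{\beta_0}$. This is impossible, since in an irreducible root system any two fundamental coweights have positive inner product. Hence $\beta(a^+)$ vanishes at some point of the polygon, and the lemma follows.
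\end{proof}

We now use conicality to produce paths. Note that the image in $\F_{\{\alpha\}}$ of a conical point of $\F_\theta$ is conical, for each $\alpha\in\theta$.

\begin{lemma}\label{steer}
Suppose that every point of $\Lambda_{\{\alpha\}}$ is conical. Let $I\subset\Pi$ be connected, and let $\alpha=\alpha_0,\dots,\alpha_k=\beta_0$ be the shortest path from $\alpha$ to $I$ in the Dynkin diagram. Assume that $\alpha_0,\dots,\alpha_{k-1}$ are saturated; there is no condition if $k=0$. Then there is a finite set $E\subset\Gamma$ such that every $c\in\Lambda$ admits a sequence $\delta_0=1$, $\delta_{t+1}\in\delta_tE$ with
$$f_c^{I,\{\beta_0\}}(\delta_to,\delta_{t+1}o)\ge1\qquad(t\ge0).$$
\end{lemma}

\begin{proof}
Write $f_c=f_c^{I,\{\beta_0\}}$. It is enough to find, for each $c\in\Lambda$, some $\gamma\in\Gamma$ with $f_c(o,\gamma o)>1$. Indeed, by compactness a finite set $E$ of such elements serves all $c\in\Lambda$, and we choose $\delta_t^{-1}\delta_{t+1}\in E$ to serve $\delta_t^{-1}c$.

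Let $c=\kappa P$ with $\kappa\in K$. Let $s_j\in K$ represent the reflection in $\alpha_j$, and put $w=s_{k-1}\cdots s_0$. By saturation $\kappa wP\in\Lambda$, so its image in $\F_{\{\alpha\}}$ is conical. Put
$$\omega=\Ad(w)\omega_\alpha,\qquad L'=wL_{\Pi\setminus\{\alpha\}}w^{-1},\qquad \fu'=\Ad(w)\fu_{\Pi\setminus\{\alpha\}}.$$
Then $L'$ is the centralizer of $\omega$, and $\fu'$ is the sum of the root spaces of the roots that are positive on $\omega$. Definition \ref{conical} and \eqref{dominant} give $\gamma_n\in\Gamma$ and $b_n\in L'$ with
$$\sup_nd(\gamma_no,\kappa b_no)<\infty,\qquad\|\Ad(b_n^{-1})|_{\fu'}\|\to0.$$
By the Iwasawa decomposition of $L'$, we may take $b_n\in L'\cap AN$.

By induction on $k$, we have $\omega=\omega_\alpha-\sum_{j<k}c_j\alpha_j^\vee$ with all $c_j>0$. Since the Dynkin diagram is a tree, it follows that $\beta_0(\omega)>0$ and that the other roots in $I$ vanish on $\omega$. So the space $\fv$ in the definition of $f_c$ lies in $\fu'$. The element $\Ad(b_n)$ preserves $\fu'$, $\fu_I$ and $\fv\oplus\fu_I$. Hence $p_I(b_n)|_\fv$ is the map induced by $\Ad(b_n)$ on the subquotient
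$$\big(\fv\oplus(\fu_I\cap\fu')\big)\big/(\fu_I\cap\fu')$$
of $\fu'$, where the sum is orthogonal. Therefore $\|p_I(b_n^{-1})|_\fv\|\to0$, and $f_c(o,\gamma_no)\to\infty$.
\end{proof}

Say that $\beta\in\Pi$ is \emph{proper} if $\{\gamma\in\Gamma:\beta(\mu(\gamma))\le C\}$ is finite for every $C$.

\begin{lemma}\label{proper}
If every point of $\Lambda_{\{\alpha\}}$ is conical and some $\beta\in\Pi$ is proper, then $\Gamma$ is $\{\alpha\}$-Anosov.
\end{lemma}

\begin{proof}
Take $E$ from Lemma \ref{steer} with $I=\Pi$. Given $\gamma\in\Gamma$, choose a Weyl chamber with apex $\gamma o$ containing $o$, and let $c_0$ be its ideal boundary. By Lemma \ref{opposite} and the invariance of $\Lambda$, there is $c\in\Lambda$ opposite to $c_0$ such that $F(c_0,c)$ is uniformly close to $\gamma o$. Lemma \ref{steer} gives a $D$-path $(\delta_to)$ of type $\{\alpha\}$ towards $c$, with $D$ independent of $\gamma$.

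By Lemma \ref{cross}, $\beta(\mu(\delta_t^{-1}\gamma))$ is uniformly bounded for some $t$. So $\delta_t^{-1}\gamma$ lies in a finite set $E'$ independent of $\gamma$. Thus $E\cup E'$ generates $\Gamma$, and $|\gamma|\le t+1$ for these generators. By Lemma \ref{track}, $\alpha(\mu(\gamma))\ge t-C$ for a constant $C$.
\end{proof}

The following lemma is the heart of the argument.

\begin{lemma}\label{key}
Suppose that every point of $\Lambda_{\{\alpha\}}$ is conical. Let $\beta\in\Pi$, and assume that all vertices other than $\beta$ on the path from $\alpha$ to $\beta$ in the Dynkin diagram are saturated. If $\beta$ is not proper, then $\beta$ is saturated.
\end{lemma}

\begin{proof}
\emph{Step 1: a minimal sequence.}
Say that a sequence $(\gamma_n)$ in $\Gamma$ has \emph{type} $T\subset\Pi$ if $\nu(\mu(\gamma_n))$ is bounded for $\nu\in T$ and tends to infinity for $\nu\notin T$. Since $\Gamma$ is discrete and $\beta$ is not proper, some type $T\ne\Pi$ contains $\beta$. Choose such a $T$ minimal under inclusion, and a sequence $(\gamma_n)$ of type $T$. Let $I$ be the component of $T$ containing $\beta$, and let $\beta_0$ be the root of $I$ nearest to $\alpha$. The path from $\alpha$ to $\beta_0$ is an initial part of the path from $\alpha$ to $\beta$, so Lemma \ref{steer} applies to $I$.

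We drop the index $T$ from $Q_T$, $L_T$, $U_T$, $U_T^-$ and $p_T$. For $q\in Q$, we write $p_I(q)$ for the restriction of $p(q)$ to $\fg_I$. On the Zariski open set $\Omega=U^-LU$, define the regular map $\ell:\Omega\to L$ by $\ell(vmu)=m$.

Apply the Cartan decomposition to $\gamma_n$, pass to a subsequence, and conjugate $\Gamma$ by an element of $K$. We then have
$$\gamma_n=g_nz_nh_n,\qquad g_n\to1,\qquad h_n\to h\in G,$$
where $z_n\in A$ is central in $L$ and $\nu(\log z_n)\to\infty$ for $\nu\notin T$. Thus $p(z_n)=1$, and
\begin{equation}\label{contract}
z_n^{-1}uz_n\to1,\qquad z_nvz_n^{-1}\to1
\end{equation}
locally uniformly in $u\in U$ and $v\in U^-$. Below, $\varepsilon_n$ stands for any sequence in $G$ tending to $1$.

\smallskip
\emph{Step 2: a semigroup.}
Put
$$S_0=\{p(\ell(h\gamma)):\gamma\in\Gamma,\ h\gamma\in\Omega\},\qquad S=\overline{S_0}\subset G_T,\qquad Z=\Lambda\cap\R_T.$$
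If $hx\in\Omega$, then $\gamma_nxP\to\ell(hx)P$ by \eqref{contract}. Since $\Lambda$ is Zariski dense, $Z$ is nonempty. Taking $x=\gamma l$ with $l\in L$ and $lP\in Z$ shows that $SZ\subset Z$.

The set $S$ is a semigroup. Indeed, let $h\gamma,h\gamma'\in\Omega$. For large $n$ write $h\gamma g_n=v_nm_nu_n$ and $h_n\gamma'=v'_nm'_nu'_n$, with convergent factors in $U^-$, $L$ and $U$. Since $u_nz_n=z_n\varepsilon_n$, the element $h\gamma\gamma_n\gamma'$ lies in $\Omega$ for large $n$, and
$$\ell(h\gamma\gamma_n\gamma')=m_nz_n\,\ell(\varepsilon_nv'_n)\,m'_n.$$
Its image under $p$ tends to $p(\ell(h\gamma))\,p(\ell(h\gamma'))$.

\smallskip
\emph{Step 3: a consequence of minimality.}
Let $\gamma,\delta\in\Gamma$ with $h\gamma\in\Omega$. Put $m=\ell(h\gamma)$, and write $\delta=ulk$ with $u\in U$, $l\in L$, $k\in K$. We claim that for every $C$ there is $C'$, independent of $\gamma$ and $\delta$, such that
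\begin{equation}\label{minimal}
\beta(\mu_T(l^{-1}m))\le C\quad\Longrightarrow\quad\nu(\mu_T(l^{-1}m))\le C'\ \text{ for all }\nu\in T.
\end{equation}
By \eqref{contract} we have $\gamma_n\gamma\gamma_n=\varepsilon_nz_n^2m\,\varepsilon_nh$, and $u^{-1}z_n^2=z_n^2\varepsilon_n$. Therefore
$$\delta^{-1}\gamma_n\gamma\gamma_n=k^{-1}\varepsilon_n\,z_n^2l^{-1}m\,\varepsilon_nh.$$
For large $n$, the Cartan projection of this element of $\Gamma$ is within $|\mu(h)|+1$ of $2\log z_n+\mu_T(l^{-1}m)$.

If \eqref{minimal} failed along a sequence of pairs $(\gamma,\delta)$, we could choose $n$ large enough for each pair. This would give a sequence in $\Gamma$ on which $\beta$ is bounded, the roots outside $T$ tend to infinity, and some root of $T$ is unbounded. A subsequence would have a type containing $\beta$ and strictly contained in $T$. This contradicts the choice of $T$.

\smallskip
\emph{Step 4: $S$ is a group.}
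Let $\pi:X\to X_I$ be the Lipschitz map that is equivariant under $p_I$ and sends $o$ to the base point $o_I$. For $c\in\R_T$, let $\bar c\in\R_I$ be its $I$-component. By the definition of the expansion functions, $f_c^{I,\{\beta_0\}}(y,y')$ equals $f^{\{\beta_0\}}_{\bar c}(\pi y,\pi y')$, computed in $X_I$.

Let $\bar Z=\{\bar c:c\in Z\}$. Every chamber of $\R_I$ has an opposite in $\bar Z$, because $SZ\subset Z$ and $h\Gamma$ is Zariski dense. So Lemma \ref{opposite} applies to $\bar Z$ at $o_I$. As $S$ maps $\bar Z$ into itself, the conclusion holds, with the same constant, at every point of $So_I$.

Now let $s=p(m)\in S_0$, where $m=\ell(h\gamma)$, and put $y=\pi(mo)\in So_I$. Choose a Weyl chamber of $X_I$ with apex $y$ containing $o_I$, and let $c_0$ be its ideal boundary. Choose $c\in Z$ such that $\bar c$ is opposite to $c_0$ and $F(c_0,\bar c)$ is uniformly close to $y$. Let $(\delta_t)$ be the sequence that Lemma \ref{steer} gives for $c$. Then $(\pi(\delta_to))$ is a $D$-path of type $\{\beta_0\}$ towards $\bar c$ starting at $o_I$, with $D$ independent of $s$.

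By Lemma \ref{cross} in $X_I$, there is $t$ such that, writing $\delta_t=ulk$, the number $\beta(\mu_T(l^{-1}m))$ is uniformly bounded. By \eqref{minimal}, $p(l)^{-1}s$ lies in a compact subset of $G_T$ independent of $s$.

Since $\Gamma$ is Zariski dense and $K$ is compact, there is a compact set $\Omega_0\subset\Omega$ such that every $k\in K$ admits $\gamma'\in\Gamma$ with $h\gamma'k^{-1}\in\Omega_0$. Then $h\gamma'\delta_t^{-1}=(h\gamma'k^{-1})\,l^{-1}u^{-1}$ lies in $\Omega$, and
$$s'=p(\ell(h\gamma'\delta_t^{-1}))=p(\ell(h\gamma'k^{-1}))\,p(l)^{-1}$$
belongs to $S_0$. The product $s's$ lies in a compact set independent of $s$. Approximating elements of $S$ by elements of $S_0$, we obtain a compact set $B\subset G_T$ such that
\begin{equation}\label{return}
\text{for every $s\in S$ there is $s'\in S$ with $s's\in B$.}
\end{equation}

Fix $s\in S$. Starting from any $x_0\in S\cap B$, use \eqref{return} to define $x_{j+1}=s'_j\,s\,x_j\in S\cap B$ with $s'_j\in S$. For $i<j$ we have $x_jx_i^{-1}\in Ss$. By compactness of $B$, these products come arbitrarily close to $1$. As $S$ is closed, $s^{-1}\in S$. So $S$ is a closed subgroup of $G_T$, and it preserves $Z$.

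\smallskip
\emph{Step 5: $S$ contains a simple factor.}
Let $\mathfrak s\subset\fg_T$ be the Lie algebra of $S$. The condition that $p(\ell(x))$ preserve $\mathfrak s$ is Zariski closed in $x\in\Omega$, and it holds on $h\Gamma\cap\Omega$. It therefore holds on $\Omega$, so $\mathfrak s$ is an ideal. We claim that $\fg_I\subset\mathfrak s$. If not, then $\mathfrak s$ lies in the sum of the other simple factors. Then all elements of $S$ near $1$ act trivially on $\fg_I$.

Consider the rational map
$$\chi(a,a',b)=\ell(a)^{-1}\,\ell(ab)\,\ell(a'b)^{-1}\,\ell(a')$$
from $G^3$ to $L$. It depends on $b$ only through $bQ\in G/Q$, and $\chi(a,a',1)=1$. Where it is defined, $p(\chi(a,a',b))\in S$ for $a,a'\in h\Gamma$ and $b\in\Gamma$.

The map $p_I\circ\chi$ is not constant. To see this, choose $\nu\in\Pi\setminus T$ adjacent to $I$, which is possible since $T\ne\Pi$ and $\Pi$ is connected. Take an $\mathfrak{sl}_2$-triple $(e_+,\nu^\vee,e_-)$ with $e_\pm$ in the root space of $\pm\nu$. A computation in $\mathrm{SL}(2,\mathbb R)$ gives
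$$\chi(\exp e_+,1,\exp e_-)=\ell(\exp e_+\exp e_-)=\exp((\log2)\nu^\vee),$$
and this element acts nontrivially on $\fg_I$.

By Zariski density, we can fix $a,a'\in h\Gamma\cap\Omega$ such that $p_I(\chi(a,a',b))$ is defined and different from $1$ on a nonempty Zariski open set $O$ of points $bQ\in G/Q$. Since $Z\ne\emptyset$, the point $Q$ lies in $\Lambda_{\Pi\setminus T}$. Each of its neighborhoods in $\Lambda_{\Pi\setminus T}$ is Zariski dense, and its orbit is dense in $\Lambda_{\Pi\setminus T}$. So there are $b_j\in\Gamma$ with $b_jQ\in O$ and $b_jQ\to Q$. The elements $p(\chi(a,a',b_j))\in S$ tend to $1$ and act nontrivially on $\fg_I$. This contradiction proves the claim.

Thus $S$ contains the connected subgroup with Lie algebra $\fg_I$. This subgroup is transitive on the factor $\R_I$ of $\R_T$ and trivial on the other factors. Since it preserves the nonempty set $Z$, some translate of $\R_I$ lies in $\Lambda$. By \eqref{sat}, $\beta$ is saturated.
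\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume $\Lambda\ne\F$, and let $\alpha\in\theta$. Every point of $\Lambda_{\{\alpha\}}$ is conical. Some simple root is not saturated; among these, let $\beta$ be one nearest to $\alpha$ in the Dynkin diagram. By Lemma \ref{key}, $\beta$ is proper. By Lemma \ref{proper}, $\Gamma$ is $\{\alpha\}$-Anosov. This holds for each $\alpha\in\theta$, so $\Gamma$ is $\theta$-Anosov.
\end{proof}

\section{Expanding groups}\label{expanding}

To pass from Theorem \ref{main} to Corollary \ref{cor}, we compare expansion with conicality. For regular groups this comparison is in \cite{KLP1}. We include a proof because we need it for arbitrary subgroups.

\begin{lemma}\label{exp}
Let $\Gamma$ be any subgroup of $G$, and let $Y\subset\F_\theta$ be closed and $\Gamma$-invariant. Then $\Gamma$ is expanding at $Y$ if and only if every point of $Y$ is conical.
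\end{lemma}

\begin{proof}
Put $Q=Q_{\Pi\setminus\theta}$ and $\fu=\fu_{\Pi\setminus\theta}$, and let $\mathfrak q$ be the Lie algebra of $Q$. Give $\F_\theta$ the $K$-invariant metric that comes from the inner product on $\fg/\mathfrak q$. Let $x=\kappa Q$ and $c=\kappa P$ with $\kappa\in K$, and write $\gamma o=\kappa bo$ with $b\in AN$. Up to isometries, $D_x\gamma^{-1}$ is the map $\Ad(b^{-1})$ on $\fg/\mathfrak q$. The Killing form identifies $\fu$ isometrically with the dual of $\fg/\mathfrak q$. Hence
\begin{equation}\label{derivative}
\min_{\|v\|=1}\|D_x\gamma^{-1}(v)\|=\|\Ad(b^{-1})|_\fu\|^{-1}=\exp f_c^\theta(o,\gamma o).
\end{equation}

Suppose that $x$ is conical, and take $c=\kappa_nP$ in \eqref{derivative}. Since $f^\theta_c(o,\kappa_ne^{a_n}o)=\min_{\alpha\in\theta}\alpha(a_n)$, the expansion factor of $\gamma_n^{-1}$ at $x$ tends to infinity.

Conversely, suppose that $\Gamma$ is expanding at $Y$ for some metric. By compactness the expansion factors can be taken uniformly larger than $1$, and by composition they can be made arbitrarily large. So there is a finite subset of $\Gamma$ such that, at each point of $Y$, one of its elements expands our metric by a factor of at least $e$. Given $x=\kappa Q\in Y$, formula \eqref{derivative} now provides a $D$-path $(\delta_to)$ of type $\theta$ towards $\kappa P$ with $\delta_0=1$. By Lemma \ref{track} and \eqref{dominant}, the points $\delta_to$ stay at bounded distance from points $\kappa k_te^{a_t}o$, where $k_t\in K\cap Q$, $a_t\in\fa^+$ and $\alpha(a_t)\to\infty$ for all $\alpha\in\theta$. Thus $x$ is conical.
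\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Every nonempty closed invariant subset of $\F_\theta$ contains $\Lambda_\theta$. So (2) and (3) are equivalent by Lemma \ref{exp}.

Assume (2). The Lie algebra of the closure of $\Gamma$ is an ideal of $\fg$, by Zariski density. Since $\Lambda_\theta\ne\F_\theta$, the group $\Gamma$ is not dense, so it is discrete. Also $\Lambda\ne\F$. Theorem \ref{main} gives (1).

Assume (1), and let $\iota$ be the opposition involution. Passing to inverses shows that $\Gamma$ is $\theta'$-Anosov for $\theta'=\theta\cup\iota\theta$. By \cite[Theorem 1.1]{KLP1}, the points of $\Lambda_{\theta'}$ are conical and pairwise opposite. In particular, the points of $\Lambda_\theta$ are conical. Now take $y\in\Lambda_{\theta'}$ and a maximal flat whose boundary contains $y$. As the rank is at least two, this boundary contains at least three flags of type $\theta$. One of them is the image of $y$, and exactly one is opposite to the image of $y$ in $\F_{\iota\theta}$. Any other one cannot be the image of a point of $\Lambda_{\theta'}$. Hence $\Lambda_\theta\ne\F_\theta$, and (2) holds.
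\end{proof}

The theorem also applies to a reducible symmetric space, one factor at a time. Let $\Gamma$ be Zariski dense, with every point of $\Lambda_\theta$ conical, and project it to a simple factor that contains a root of $\theta$. The image is Zariski dense, hence dense or discrete, and conical points project to conical points. So the image is Anosov with respect to the roots of $\theta$ in that factor, or it acts minimally on the Furstenberg boundary of that factor.

\begin{thebibliography}{00}

\bibitem{BM} A. F. Beardon and B. Maskit, `Limit points of Kleinian groups and finite sided fundamental polyhedra', {\em Acta Math.} 132 (1974), 1--12.

\bibitem{Be} Y. Benoist, `Propri\'et\'es asymptotiques des groupes lin\'eaires', {\em Geom. Funct. Anal.} 7 (1997), 1--47.

\bibitem{BPS} J. Bochi, R. Potrie and A. Sambarino, `Anosov representations and dominated splittings', {\em J. Eur. Math. Soc.} 21 (2019), 3343--3414.

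\bibitem{Bo} B. H. Bowditch, `Geometrical finiteness with variable negative curvature', {\em Duke Math. J.} 77 (1995), 229--274.

\bibitem{DH} S. Dey and S. Hurtado, `Remarks on discrete subgroups with full limit sets in higher rank Lie groups', arXiv:2405.10209.

\bibitem{GM} I. Ya. Goldsheid and G. A. Margulis, `Lyapunov indices of a product of random matrices', {\em Russian Math. Surveys} 44 (1989), no. 5, 11--71.

\bibitem{GW} O. Guichard and A. Wienhard, `Anosov representations: domains of discontinuity and applications', {\em Invent. Math.} 190 (2012), 357--438.

\bibitem{JS} M. Jacques and I. Short, `Semigroups of isometries of the hyperbolic plane', {\em Int. Math. Res. Not.} (2022).

\bibitem{KKL} M. Kapovich, S. Kim and J. Lee, `Structural stability of meandering-hyperbolic group actions', {\em J. Inst. Math. Jussieu} 23 (2024).

\bibitem{KaL} M. Kapovich and B. Leeb, `Relativizing characterizations of Anosov subgroups, I', {\em Groups Geom. Dyn.} 17 (2023), 1005--1071; arXiv:1807.00160.

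\bibitem{KLP1} M. Kapovich, B. Leeb and J. Porti, `Anosov subgroups: dynamical and geometric characterizations', {\em Eur. J. Math.} 3 (2017), 808--898.

\bibitem{KLP2} M. Kapovich, B. Leeb and J. Porti, `A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings', {\em Geom. Topol.} 22 (2018), 3827--3923.

\bibitem{Ki} S. Kim, `Limit sets for convex cocompact groups in higher rank symmetric spaces', arXiv preprint (2018).

\bibitem{KL} B. Kleiner and B. Leeb, `Rigidity of invariant convex sets in symmetric spaces', {\em Invent. Math.} 163 (2006), 657--676.

\bibitem{La} F. Labourie, `Anosov flows, surface groups and curves in projective space', {\em Invent. Math.} 165 (2006), 51--114.

\bibitem{Qu} J.-F. Quint, `Groupes convexes cocompacts en rang sup\'erieur', {\em Geom. Dedicata} 113 (2005), 1--19.

\bibitem{Su} D. Sullivan, `Quasiconformal homeomorphisms and dynamics II: structural stability implies hyperbolicity for Kleinian groups', {\em Acta Math.} 155 (1985), 243--260.

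\end{thebibliography}

\end{document}
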